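\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\title[Hessian estimates for concave equations]{Hessian estimates for concave equations with quadratically degenerate ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior Hessian estimates for every concave elliptic equation whose ellipticity in each direction $e$ degenerates no faster than $|D^2u\,e|^{-2}$. The equation need not be rotation invariant, the solution need not be convex, and the exponent $2$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}

This note gives a structure condition under which a fully nonlinear equation
\begin{equation}\label{eq}
F(D^2u,x)=0
\end{equation}
has a priori interior Hessian estimates. Here $\mathcal U$ is an open subset of the space $\mathcal S$ of symmetric $n\times n$ matrices, $F\in C^1(\mathcal U\times B_4)$, and $F_M=(\partial F/\partial M_{ij})$ is positive definite. For constants $0<\kappa\le1\le L$ we assume the following.
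\begin{itemize}
\item[(H1)] Each set $\mathcal A_x=\{M\in\mathcal U:F(M,x)\ge0\}$ is convex, closed in $\mathcal S$, and preserved by adding nonnegative matrices. It contains $LI$ but not $-LI$.
\item[(H2)] $|F_x|\le L\tr F_M$ on $\{F=0\}$.
\item[(H3)] $\displaystyle\langle F_Me,e\rangle\ge\frac{\kappa\tr F_M}{1+|Me|^2}$ on $\{F=0\}$, for all unit vectors $e$.
\end{itemize}

\begin{theorem}\label{main}
Assume (H1)--(H3), and let $u\in C^3(B_4)$ solve \eqref{eq}. Then
\[
\sup_{B_1}|D^2u|\le\exp\Big[C(n,\kappa,L)\big(1+\|Du\|_{L^\infty(B_4)}\big)^5\Big].
\]
\end{theorem}

\begin{corollary}\label{visc}
Under (H1)--(H3), every locally Lipschitz viscosity solution of \eqref{eq} is $C^2$, with locally H\"older continuous Hessian. If $F$ is independent of $x$, every entire $C^3$ solution with $|Du|\le C(1+|x|)$ is a quadratic polynomial.
\end{corollary}

By the Cauchy--Schwarz inequality, (H3) follows from
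\begin{equation}\label{metric}
F_M\ge\kappa\,(\tr F_M)\,(I+M^2)^{-1}.
\end{equation}
This says that the normalized linearized operator dominates the inverse of the induced metric on the gradient graph $(x,Du(x))$. For functions of the eigenvalues $\lambda_i$ of $M$, it reads $F_i\,(1+\lambda_i^2)\ge\kappa\sum_jF_j$ with $F_i=\partial F/\partial\lambda_i$. Let $\sigma_k$ be the elementary symmetric functions and $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$.

\begin{corollary}\label{ex}
Let $\delta>0$. Theorem \ref{main} and Corollary \ref{visc} apply in all dimensions to
\begin{itemize}
\item[(a)] Krylov's equation \cite{K} $\sigma_k(\lambda)=\sum_{l<k}\alpha_l(x)\sigma_l(\lambda)$, $\lambda\in\Gamma_k$, where $2\le k\le n$, $\alpha_l\ge0$ and $\alpha_{k-1}+\alpha_{k-2}\ge\delta$;
\item[(b)] $\sum\arctan\lambda_i=\Theta(x)$, where either $\Theta\equiv(n-2)\pi/2$ or $(n-2)\pi/2+\delta\le\Theta\le n\pi/2-\delta$;
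\item[(c)] $\sum_{j=1}^J1/\sigma_2(A_j^TD^2u\,A_j)=1$, where the $A_j$ are constant invertible matrices and each $A_j^TD^2u\,A_j$ has eigenvalues in $\Gamma_2$.
\end{itemize}
The constants depend on $\alpha_l$ and $\Theta$ only through $\delta$ and their $C^1$ norms.
\end{corollary}

Convexity cannot be dropped from (H1): the subcritical special Lagrangian equation satisfies \eqref{metric} and has singular solutions \cite{NV}. Section 3 shows that Lipschitz dependence on $x$ cannot be relaxed to H\"older dependence, and that the exponent $2$ in (H3) cannot be raised. Nor can $|Me|$ be replaced by the operator norm $|M|$. Our second theorem describes what remains true under the weaker condition
\begin{equation}\label{scalar}
F_M\ge\kappa\,(\tr F_M)\,(1+|M|)^{-q}I\quad\text{on }\{F=0\}.
\end{equation}

\begin{theorem}\label{second}
Assume (H1), (H2) and \eqref{scalar}, and let $u\in C^3(B_4)$ solve \eqref{eq}.
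\begin{itemize}
\item[(i)] Let $q=2$. There are $\ell,C>0$ depending only on $n,\kappa,L$ with the following property. If $0<\rho\le\ell$ and $|Du(x)-Du(y)|\le\ell$ whenever $|x-y|\le\rho$, then $|D^2u|\le C/\rho$ in $B_1$.
\item[(ii)] Let $q\ge2$, $1-2/q<\alpha<1$, and let $F$ be independent of $x$. Then, with $\eta=1-q(1-\alpha)/2$,
\[
|D^2u(0)|\le C(n,\kappa,L,q,\alpha)\big(1+[Du]_{C^\alpha(B_4)}\big)^{1/\eta}.
\]
\end{itemize}
\end{theorem}

Part (i) covers the complex versions of (a) and (b), among them the complex $\sigma_2$ equation, the $J$-equation and the supercritical deformed Hermitian Yang--Mills equation. Part (ii) covers the real and complex equations $\sigma_k=1$, with $q=k$. It extends to general concave equations the H\"older threshold found by Urbas \cite{U} for the real Monge--Amp\`ere equation.

Hessian estimates for $\sigma_2(D^2u)=1$ go back to Heinz \cite{H} for $n=2$ and Warren--Yuan \cite{WY} for $n=3$. Pogorelov's example \cite{P} rules them out for $\sigma_k$ with $k\ge3$. Under convexity type assumptions they were obtained in all dimensions by Guan--Qiu \cite{GQ}, McGonagle--Song--Yuan \cite{MSY} and Shankar--Yuan \cite{SY1}. The unrestricted problem, left open in \cite{MSY}, was solved by Shankar--Yuan \cite{SY2} for $n=4$ and recently by Li--Wu \cite{LW1} for all $n$. Chen--Zhou--Zhu \cite{CZZ} allow H\"older right hand sides. Qiu--Yan \cite{QY} and Li--Wu \cite{LW2} then treated $\sigma_k/\sigma_l=1$ with $k-l\le2$, a restriction shown to be necessary by Lu \cite{Lu}. It is noted in \cite{LW2} that the argument extends to a class of more general Hessian equations. For (b) the estimates are due to Wang--Yuan \cite{WdY} for constant phase, and to Zhou \cite{Z} and Ding \cite{D} for Lipschitz phase.

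These works concern symmetric functions of the eigenvalues, and they draw on that symmetry, typically through a Jacobi inequality or a Pogorelov estimate such as that of Chou--Wang \cite{CW}. The closest one is \cite{LW1}, where the inequality $F_1\lambda_1^2\ge c\sum F_j$ enters the construction of a barrier. Theorem \ref{main} shows that an inequality of this kind is the only algebraic information needed beyond concavity. It does not contain the H\"older case of \cite{CZZ}, or the case of a variable phase reaching the critical value in \cite{D}.

Our argument applies the maximum principle to the first order Taylor remainder of $u$, which is a subsolution up to a controlled error (Step 1). If $Du$ oscillates little at scale $\rho$, an exponential of the remainder at that scale is a strong subsolution wherever the Hessian exceeds the difference quotients. This controls the remainder at scale $\rho/2$ with a small loss (Step 2). The losses are summable, and Theorem \ref{second} follows (Step 3). Finally, (H3) and a two point maximum principle exclude jumps of $Du$ (Step 4). The remainder is a flat analogue of the noncollapsing quantity of Andrews \cite{A}. The concave modulus in Step 4 follows Ishii--Lions \cite{IL}, and the auxiliary weights follow Bernstein's method.

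We have not tried to optimize the power $5$ in Theorem \ref{main}. We do not know whether $\|Du\|_{L^\infty}$ can be replaced by $\|u\|_{L^\infty}$ in this generality.

\section{Proof}

Write $A\cdot B=\tr(AB)$ and $A(\xi)=\langle A\xi,\xi\rangle$. The positive constants $c,C$ depend only on $n,\kappa,L$, and also on $q,\alpha$ for Theorem \ref{second}(ii). Steps 1--3 use only (H1), (H2) and \eqref{scalar}. Note that (H3) implies \eqref{scalar} with $q=2$.

\medskip
\noindent\textbf{Step 1. Normalization.}
By (H1) and $F_M>0$, for each $M\in\mathcal S$ and $x\in B_4$ there is exactly one $t$ with $F(M-tI,x)=0$, namely the largest $t$ with $M-tI\in\mathcal A_x$. We replace $F(M,x)$ by this number. The zero set is unchanged, and viscosity solutions are understood with respect to the new operator. It is concave in $M$ by (H1) and $C^1$ by the implicit function theorem. Its derivatives are the old $F_M/\tr F_M$ and $F_x/\tr F_M$, taken at $(M-tI,x)$. Hence on all of $\mathcal S\times B_4$,
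\[
F(M+tI,x)=F(M,x)+t,\qquad \tr F_M=1,\qquad |F_x|\le L,\qquad |F(0,x)|\le L.
\]

The constant matrix $a_0=F_M(0,0)$ satisfies $cI\le a_0\le I$. By concavity,
\begin{equation}\label{sub}
a_0\cdot D^2u\ge-5L.
\end{equation}
In particular, at any point and for any $K\ge0$,
\begin{equation}\label{onesided}
D^2u\le KI\quad\Longrightarrow\quad|D^2u|\le C(1+K).
\end{equation}

Put $a=a(x)=F_M(D^2u(x),x)$ and $\mathcal L=a\cdot D^2_x$. Differentiating the equation gives $|\mathcal LDu|\le L$. Concavity gives
\begin{equation}\label{conc}
F(Y,x)\le a\cdot\big(Y-D^2u(x)\big)\quad\text{for all }Y\in\mathcal S.
\end{equation}
Define the remainder
\[
R(x,h)=u(x+h)-u(x)-\langle Du(x),h\rangle .
\]
Since $F(D^2u(x+h),x)\ge-L|h|$, we have for fixed $h$
\begin{equation}\label{LR}
\mathcal LR\ge-2L|h|,\qquad D_xR=Du(x+h)-Du(x)-D^2u(x)h.
\end{equation}
If $F$ is independent of $x$, then $\mathcal LR\ge0$.

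\medskip
\noindent\textbf{Step 2. Halving the scale.}
For $K\ge1$, $0<\nu\le1$ and $\rho>0$, consider the conditions
\begin{equation}\label{hyp}
a(x)\ge\frac{\nu I}{(K+|D^2u(x)|)^2},\qquad \max_{|h|\le\rho}R(x,h)\le\frac K2\rho^2 .
\end{equation}
We claim the following for a small constant $c_1$. \emph{Let $d,\varepsilon\in(0,1]$, let \eqref{hyp} hold in $B_{2d}(x_0)\subset B_3$, and suppose}
\begin{equation}\label{small}
K\rho\le c_1\varepsilon^3\min\{\sqrt\nu\,d,\ \nu\}.
\end{equation}
\emph{Then}
\begin{equation}\label{half}
\max_{|h|\le\rho/2}R(x_0,h)\le(1+17\varepsilon)\frac K2\Big(\frac\rho2\Big)^2 .
\end{equation}
\emph{If $F$ is independent of $x$, the minimum in \eqref{small} may be replaced by $\sqrt\nu\,d$.}

We have $\rho\le d/4$ by \eqref{small}. We first show
\begin{equation}\label{osc}
|Du(x+h)-Du(x)|\le CK\rho\quad\text{for }x\in\overline B_d(x_0),\ |h|\le\rho .
\end{equation}
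For $y\in B_{2d}(x_0)$, the function $v(h)=K\rho^2/2-R(y,h)$ is nonnegative in $B_\rho$. It equals $K\rho^2/2$ at $0$, and $a_0\cdot D^2v\le5L$ by \eqref{sub}. Apply the mean value inequality on the ellipsoid $a_0^{1/2}B_\rho$, which lies between $B_{c\rho}$ and $B_\rho$. It shows that $|u-l_y|$ has average at most $CK\rho^2$ on $B_{c\rho}(y)$, where $l_y$ is the affine function tangent to $u$ at $y$. If $y,y'\in B_{2d}(x_0)$ and $|y-y'|\le c\rho/2$, the same bound then holds for $|l_y-l_{y'}|$ on $B_{c\rho/2}(y)$. So the slope of $l_y-l_{y'}$ is at most $CK\rho$. Subdividing the segment from $x$ to $x+h$ gives \eqref{osc}.

Fix a unit vector $e=e_0$, and let $e_1,\dots,e_n$ be the standard basis. Put
\[
w_i(x)=\frac{R(x,\rho e_i)}{K\rho^2},\qquad G=\frac1{2n+2}\sum_{i=0}^n\exp w_i .
\]
On $\overline B_d(x_0)$ we have $-C\le w_i\le1/2$ by \eqref{osc} and \eqref{hyp}, so $0<G<1$. Consider
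\[
\Psi(x,t)=\frac{R(x,te)-(1+\varepsilon)Kt^2/2}{K\rho^2}+\varepsilon G(x)-\frac{|x-x_0|^2}{d^2}
\]
on $\overline B_d(x_0)\times[0,\rho]$. It suffices to prove $\Psi\le2\varepsilon$, since taking $x=x_0$ and $t\le\rho/2$ then gives \eqref{half}.

Suppose $\max\Psi>2\varepsilon$. We have $\Psi\le\varepsilon$ if $t=0$, $t=\rho$ or $|x-x_0|=d$. So the maximum is attained at an interior point $(x,t)$, and there $R(x,te)>\varepsilon K\rho^2$. Since $R(x,te)\le CK\rho t$ by \eqref{osc}, we get $t\ge c\varepsilon\rho$. Let $M=D^2u(x)$ and $T=\rho\max_i|Dw_i(x)|$. We show that
\begin{equation}\label{T}
T\ge c\varepsilon .
\end{equation}

Suppose first that $M(e)\ge(1+\varepsilon/2)K$. By \eqref{hyp},
\[
u_e(x+\rho e)-u_e(x)=\frac{R(x,\rho e)+R(x+\rho e,-\rho e)}\rho\le K\rho .
\]
Then \eqref{LR} gives $\rho\,\partial_ew_0\le-\varepsilon/2$, and \eqref{T} follows.

Suppose next that $M(e)<(1+\varepsilon/2)K$. From $\partial_t\Psi=0$ we get $u_e(x+te)-u_e(x)=(1+\varepsilon)Kt$. By \eqref{LR}, the derivative of $R(\cdot,te)$ in direction $e$ is therefore
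\[
t\big[(1+\varepsilon)K-M(e)\big]\ge c\varepsilon^2K\rho .
\]
Now $\partial_e\Psi=0$ yields $c\varepsilon^2\le\varepsilon T+2\rho/d$. As $\rho/d\le c_1\varepsilon^3$, we again obtain \eqref{T}.

By \eqref{LR} and \eqref{osc}, $|Me_i|\le K(T+C)$ for $1\le i\le n$. With \eqref{T} this gives $K+|M|\le CKT/\varepsilon$. The first condition in \eqref{hyp} now implies
\[
\max_i a(Dw_i)\ge\frac{\nu T^2}{\rho^2(K+|M|)^2}\ge\frac{c\nu\varepsilon^2}{(K\rho)^2}.
\]
Use \eqref{LR} and $\mathcal L\exp w_i=(\mathcal Lw_i+a(Dw_i))\exp w_i$. At the maximum point,
\[
0\ge\mathcal L\Psi\ge\frac{c\nu\varepsilon^3}{(K\rho)^2}-\frac C{K\rho}-\frac2{d^2}.
\]
The middle term is absent if $F$ is independent of $x$. For small $c_1$ this contradicts \eqref{small}, and the claim is proved.

\medskip
\noindent\textbf{Step 3. Proof of Theorem \ref{second}.}
There is a constant $c_0$ with the following property. \emph{If \eqref{hyp} holds in $B_d(x_0)\subset B_3$ with $d\le1$, then}
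\begin{equation}\label{iter}
K\rho\le c_0\min\{\sqrt\nu\,d,\ \nu\}\quad\Longrightarrow\quad D^2u(x_0)\le2KI.
\end{equation}
Again the minimum may be replaced by $\sqrt\nu\,d$ if $F$ is independent of $x$.

Indeed, for $j\ge0$ put
\[
\varepsilon_j=\frac{2^{-j/4}}{200},\qquad d_j=\varepsilon_jd,\qquad\rho_j=2^{-j}\rho,\qquad K_j=K\prod_{i<j}(1+17\varepsilon_i).
\]
Then $\sum2d_j<d$ and $K_j\le2K$. With $c_0=c_1/(2\cdot200^4)$, condition \eqref{small} holds for $(K_j,\rho_j,\varepsilon_j,d_j)$ for every $j$. By Step 2 and induction, \eqref{hyp} holds for $(K_j,\rho_j)$ in the ball of radius $d-\sum_{i<j}2d_i$ about $x_0$. Hence $R(x_0,h)\le K|h|^2$ whenever $|h|=\rho_j$. Letting $j\to\infty$ proves \eqref{iter}.

Let $q=2$. Take $\nu=\kappa$, $d=1$, $\ell=c_0\kappa/2$ and $K=2\ell/\rho$, with $\rho\le\ell$. Then \eqref{iter} and \eqref{onesided} give
\begin{equation}\label{epsreg}
R\le\ell\rho\ \text{ in }B_2\times\overline B_\rho\quad\Longrightarrow\quad|D^2u|\le C/\rho\ \text{ in }B_1 .
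\end{equation}
This contains part (i).

For part (ii), put $\gamma=(1-\alpha)/\eta$ and $H=[Du]_{C^\alpha(B_4)}$. Let $x_0\in B_1$ maximize $(1-|x|)^\gamma|D^2u(x)|$, and put $d=(1-|x_0|)/2$ and $A=|D^2u(x_0)|$. Then $|D^2u|\le2^\gamma A$ in $B_d(x_0)$, and $|D^2u(0)|\le(2d)^\gamma A$. We may assume that $A$ is large.

Take $K=cA\ge1$, with $c$ so small that $D^2u(x_0)\le2KI$ would contradict \eqref{onesided}. The first condition in \eqref{hyp} holds in $B_d(x_0)$ with $\nu=cK^{2-q}$. By \eqref{iter}, the second one must fail somewhere in that ball for
\[
\rho=c_0\sqrt\nu\,d/K=c\,dK^{-q/2}.
\]
Since $R(x,h)\le H|h|^{1+\alpha}$, this means $K\rho^{1-\alpha}<2H$. Thus $(Kd^\gamma)^\eta\le CH$, which proves (ii).

\medskip
\noindent\textbf{Step 4. Proof of Theorem \ref{main}.}
Let $m=1+\|Du\|_{L^\infty(B_4)}$. For a small constant $\theta=\theta(n,\kappa,L)$, put
\[
\beta=\theta^2m^{-4},\qquad\rho=\exp(-4m/\beta).
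\]
With Step 5 in mind, we assume in place of (H3) only that
\begin{equation}\label{weak}
F_M(e)\ge\frac{\kappa}{1+|Me|^2+\tau^2|M|^2}\quad\text{on }\{F=0\},\ |e|=1,
\end{equation}
for some $0\le\tau\le\beta^4$. This implies \eqref{scalar} with $q=2$ and constant $\kappa/2$. Let $\ell<1$ be the corresponding constant in \eqref{epsreg}. It suffices to prove $R\le\ell\rho$ in $B_2\times\overline B_\rho$.

Fix $x_0\in B_2$ and set
\[
\omega(r)=\beta\log\Big(1+\frac r\rho\Big),\qquad\psi(x)=\frac{\ell}{3m^2}|Du(x)|^2-2m|x-x_0|^2,
\]
\[
\Phi(x,h)=\frac{R(x,h)}{|h|}-\omega(|h|)+\psi(x),\qquad|x-x_0|\le1,\ |h|\le1.
\]
This function is continuous if we put $\Phi(x,0)=\psi(x)$. We show that $\Phi\le2\ell/3$. For $x=x_0$ and $|h|\le\rho$, this gives $R\le(2\ell/3+\beta\log2)|h|\le\ell\rho$, as required.

Suppose that $\Phi$ has a maximum $\Phi_*>2\ell/3$ at $(x,h)$. Then $r=|h|>0$ and
\[
2m\ge R(x,h)/r>\ell/3+\omega(r)+2m|x-x_0|^2 .
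\]
So $|x-x_0|<1$ and $r<\sqrt\rho$. Thus the function
\[
Q=|h|(\Phi-\Phi_*)=R+|h|\big(\psi-\omega(|h|)-\Phi_*\big)
\]
has an interior maximum, equal to $0$, at $(x,h)$. Write $e=h/r$, $M=D^2u(x)$ and $N=D^2u(x+h)$.

The condition $D_hQ=0$ says $Du(x+h)-Du(x)=\mu h$, where $\mu r=R/r+r\omega'(r)$. Hence, for small $\theta$,
\begin{equation}\label{mu}
\ell/3\le\mu r\le2m,\qquad\mu\ge\frac{\ell}{3\sqrt\rho}\ge\beta^{-2},\qquad Lr\le1 .
\end{equation}
The condition $D_xQ=0$ then says
\begin{equation}\label{eig}
\mu e=Me-D\psi=M\Big(e-\frac{2\ell}{3m^2}Du\Big)+4m(x-x_0).
\end{equation}
The condition $D^2_hQ\le0$ says
\begin{equation}\label{P}
P:=\mu(I-e\otimes e)+(r\omega)''\,e\otimes e-N\ge0 .
\end{equation}
Here $0\le(r\omega)''\le2\beta/r\le C\beta\mu$. So $|N|+|P|\le C\mu$ by \eqref{onesided}.

By \eqref{eig}, the derivative of $D_xQ$ with respect to $h$ in direction $e$ is
\[
V=Ne-Me+D\psi=Ne-\mu e .
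\]
The second derivative of $Q$ in direction $(\xi,te)$ is therefore
\[
D^2_xQ(\xi)+2t\langle V,\xi\rangle-t^2P(e)\le0 .
\]
Choosing $t=c\langle V,\xi\rangle/\mu$ gives $D_x^2Q+cV\otimes V/\mu\le0$. We contract this with $a=a(x)$, and use
\[
\mathcal LQ\ge a\cdot(N-M)-Lr+r\mathcal L\psi,\qquad\mathcal L\psi\ge cm^{-2}\,a\cdot M^2-Cm .
\]
The result is
\[
\big[a\cdot(N-M)+Lr\big]+\frac c\mu\,a(V)+\frac{cr}{m^2}\,a\cdot M^2\le Cmr .
\]
The bracket is nonnegative by \eqref{conc}, since $F(N,x)\ge-Lr$. So each of the three terms is at most $Cmr$. By \eqref{mu},
\[
a\cdot(N-M)\le Cm^2/\mu,\qquad a(V)\le Cm^2,\qquad a\cdot M^2\le Cm^3 .
\]
Since $a(M\xi)\le(a\cdot M^2)|\xi|^2$, we deduce from \eqref{eig} and $Ne=V+\mu e$ that
\begin{equation}\label{ae}
\mu^2a(e)\le Cm^3,\qquad a(Ne)\le Cm^3 .
\end{equation}

We now use \eqref{weak}. Suppose that $X\in\mathcal S$ and $\sigma\ge1$ satisfy
\begin{equation}\label{X}
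X\ge N,\qquad|Xe|\le\sigma,\qquad\tau|X|\le\sigma .
\end{equation}
Put $Y=X+\sigma e\otimes e$ and $t=F(Y,x)$, so that $t\ge F(X,x)\ge-Lr\ge-1$. We claim that
\[
t\ge\frac{\kappa}{19\sigma}-Lr .
\]
This is clear if $t>1$. Otherwise $Y-tI$ lies on the zero set, with $|(Y-tI)e|\le3\sigma$ and $\tau|Y-tI|\le3\sigma$. Then $F_M(Y,x)(e)\ge\kappa/(19\sigma^2)$ by \eqref{weak}. Concavity gives $t\ge F(X,x)+\sigma F_M(Y,x)(e)$, and the claim follows.

On the other hand, $t\le a\cdot(N-M)+a\cdot(X-N)+\sigma a(e)$ by \eqref{conc}. Combining the two bounds and multiplying by $\mu$, we get
\begin{equation}\label{key}
\frac\mu\sigma\le C\Big(m^2+\mu\,a\cdot(X-N)+m^3\frac\sigma\mu\Big).
\end{equation}

\emph{Case 1: $N(e)\ge-\beta\mu$.} By \eqref{P}, $P(e)\le C\beta\mu$, and so $|Pe|^2\le|P|\,P(e)\le C\beta\mu^2$. Hence $|Ne|\le C_1\sqrt\beta\,\mu$ for a constant $C_1\ge1$. For small $\theta$, conditions \eqref{X} hold with $X=N$ and $\sigma=C_1\sqrt\beta\,\mu\ge1$. Then \eqref{key} gives $m^2/\theta\le Cm^2$, which is false for small $\theta$.

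\emph{Case 2: $N(e)<-\beta\mu$.} Take
\[
X=N+\frac{Ne\otimes Ne}{|N(e)|},\qquad\sigma=\beta^2\mu\ge1 .
\]
Then $Xe=0$ and $|X|\le C\mu/\beta$, so \eqref{X} holds for small $\theta$. By \eqref{ae}, $\mu\,a\cdot(X-N)\le Cm^3/\beta$. Now \eqref{key} gives $1/\beta\le Cm^3$, which is again false for small $\theta$.

Thus $\Phi\le2\ell/3$, and \eqref{epsreg} gives $|D^2u|\le C\exp(4m^5/\theta^2)$ in $B_1$. This proves Theorem \ref{main}.

\medskip
\noindent\textbf{Step 5. Proof of Corollary \ref{visc}.}
We first note that a bound $|D^2u|\le K$ implies an interior $C^{2,\alpha}$ bound. Choose $\kappa'>0$ with $F_M\ge\kappa'I$ for $|M|\le K$. Let $\mathcal P(Y)=\min\{b\cdot Y:b\ge\kappa'I,\ \tr b=1\}$. The operator $\sup_X[F(X,x)+\mathcal P(M-X)]$ is concave, uniformly elliptic and $L$-Lipschitz in $x$, and it equals $F$ for $|M|\le K$. So \cite[Theorems 6.6 and 8.1]{CC} apply. For an entire solution with $|Du|\le C(1+|x|)$, the functions $u(rx)/r^2$, $r\ge1$, thus have Hessians uniformly bounded in $C^\alpha(B_{1/2})$. Letting $r\to\infty$ shows that $D^2u$ is constant.

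Now let $u$ be a locally Lipschitz viscosity solution. After translating and dilating, we may assume that the equation holds in $B_5$ and that $|Du|\le m$ there, with $m\ge1$. It suffices to prove regularity near $0$. Let $\varphi$ be the mollification of $u$ at a small scale $s$. On $\overline B_4$,
\[
|\varphi-u|\le ms,\qquad|D\varphi|\le m,\qquad|D^2\varphi|\le Cm/s .
\]
For fixed $(X,y)$, concavity gives
\[
F(X,y)+F_M(X,y)\cdot(D^2u-X)\ge-Ls\quad\text{in }B_s(y).
\]
This constant coefficient inequality holds in the viscosity sense, hence in distributions. Mollifying at $y$ and taking $X=D^2\varphi(y)$ yields $F(D^2\varphi(y),y)\ge-Ls$.

Let $\tau=s^2$, let $\tilde F$ be the mollification of $F$ in $(M,x)$ at scale $\tau$, and put
\[
F^\tau=(1-\tau)\tilde F+\tau\tr M/n .
\]
This operator is smooth, concave, uniformly elliptic and normalized as in Step 1, with $2L$ in place of $L$. Also $|F^\tau-F|\le C\tau(1+|M|)$. So $|F|\le C\tau(1+|M|)$ within distance $\tau$ of a zero $(M,x)$ of $F^\tau$. It follows from (H3) that $F^\tau$ satisfies \eqref{weak}, with a constant $c$ in place of $\kappa$. By Evans--Krylov theory \cite[Chapter 17]{GT}, there is $v\in C^\infty(\overline B_4)$ with
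\[
F^\tau(D^2v,x)=0\ \text{ in }B_4,\qquad v=\varphi\ \text{ on }\partial B_4 .
\]

Since $F^\tau(D^2\varphi,x)\ge-Cms$, comparison gives $v\ge\varphi+Cms(|x|^2-16)$. For an upper bound, maximize
\[
v(x)-u(z)-m|x-z|^2/s+C_2ms|x|^2
\]
over $\overline B_4\times\overline B_{4+2s}$. At the maximum, $|x-z|\le s$. If $x$ is interior, then $D^2v(x)\le(2m/s)I$, so $|D^2v(x)|\le Cm/s$ by \eqref{onesided}. The supersolution property of $u$ at $z$ then gives
\[
0\ge F(D^2v(x),z)+2C_2ms\ge(2C_2-C)ms,
\]
which is impossible for large $C_2$. So $|x|=4$, and we conclude that $|v-u|\le Cms$ in $B_4$.

Let $d=4-|x|$. By \eqref{sub} for $F^\tau$, we have $a_0\cdot D^2(v-\varphi)\ge-Cm/s$. Since $d$ is concave, $Cm(2d-d^2/s)$ is an upper barrier for $v-\varphi$ in $\{0<d<s\}$. With the lower barrier above, this gives $|Dv|\le Cm$ on $\partial B_4$. As $|\mathcal LDv|\le L$ and $\mathcal L|x|^2=2$ for the linearization at $v$, the same bound holds in $B_4$.

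For small $s$, Step 4 therefore bounds $D^2v$ in $B_1$ independently of $s$. So $v$ is bounded in $C^{2,\alpha}(B_{1/2})$, and $v\to u$ uniformly as $s\to0$. \qed

\section{Examples}

\noindent\textbf{Proof of Corollary \ref{ex}.}
Constants may now depend on the data of the equations.

(a) Take $F=1-\sum_{l<k}\alpha_l\sigma_l/\sigma_k$ on $\{\lambda\in\Gamma_k\}$. It is concave, because $(\sigma_k/\sigma_l)^{1/(k-l)}$ is positive and concave. Put $q_j=\sigma_j/\sigma_{j-1}$. Newton's inequalities give $q_1\ge\dots\ge q_k>0$ and
\[
\frac{n-j+1}{j}\le\sum_i\partial_iq_j=n-j+1-(n-j+2)\frac{\sigma_j\sigma_{j-2}}{\sigma_{j-1}^2}\le n .
\]
On $\{F\ge0\}$ we have $q_k\ge\alpha_{k-1}$ and $q_kq_{k-1}\ge\alpha_{k-2}$. So $q_{k-1}\ge c$ and $\sigma_1,\dots,\sigma_k\ge c$ there. Hence $\mathcal A_x$ is closed in $\mathcal S$.

Fix $i$, and write $\sigma_j'$ for $\sigma_j$ with $\lambda_i$ omitted. For $2\le j\le k$, put $r_j=\sigma'_{j-1}/\sigma'_{j-2}>0$. By Newton's inequality,
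\[
\partial_iq_j=\frac{(\sigma_{j-1}')^2-\sigma'_j\sigma'_{j-2}}{\sigma_{j-1}^2}\ge\frac1j\Big(\frac{r_j}{\lambda_i+r_j}\Big)^2 .
\]
In particular $F_M>0$, and (H1) holds. As $\lambda_i\to\infty$, $q_j$ increases to $r_j$, so $r_j\ge q_j$. Therefore
\begin{equation}\label{q1}
\partial_iq_j\ge\frac1j\Big(\frac{q_j}{|\lambda_i|+q_j}\Big)^2,
\end{equation}
which also holds for $j=1$. Next, $q_{k-1}\le r_k+|\lambda_i|$. For $\lambda_i\ge0$ this follows from $\sigma_{k-2}\ge\sigma_{k-2}'$. For $\lambda_i<0$ it follows from monotonicity, since $r_k$ is the value of $q_{k-1}$ at $\lambda_i=0$. Hence
\begin{equation}\label{q2}
\partial_iq_k\ge\frac1{4k}\quad\text{if }|\lambda_i|\le q_{k-1}/2 .
\end{equation}

On $\{F=0\}$ the numbers $\theta_l=\alpha_l\sigma_l/\sigma_k$ sum to one, and
\[
F_i=\sum_{l<k}\theta_l\sum_{j=l+1}^k\frac{\partial_iq_j}{q_j}.
\]
Thus $c/q_k\le\sum F_i\le C/q_k$. Since $\sigma_l/\sigma_k\le C/q_k$, we get (H2). Moreover,
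\[
q_kF_i\ge\partial_iq_k+\alpha_{k-2}\frac{\partial_iq_{k-1}}{q_{k-1}^2}.
\]
If $\alpha_{k-1}\ge\delta/2$, then $q_k\ge\delta/2$, and the first term is at least $c/(1+\lambda_i^2)$ by \eqref{q1}. Otherwise $\alpha_{k-2}\ge\delta/2$. Then either \eqref{q2} applies, or the second term is at least $c/\lambda_i^2$ by \eqref{q1}. This proves \eqref{metric}.

(b) Here $F_M=(I+M^2)^{-1}$, so \eqref{metric} holds with $\kappa=1/n$. The sets $\mathcal A_x$ are convex by Yuan \cite{Y}. In the variable case $\Theta$ stays away from all the values $(n-2j)\pi/2$, so some eigenvalue is bounded. Hence $\tr F_M\ge c$, which gives (H2).

(c) Take $F=1-\sum_j1/\sigma_2(A_j^TMA_j)$. It is concave, and each $\sigma_2(A_j^TMA_j)\ge1$ on $\{F\ge0\}$, so (H1) holds. By (a) and scaling, $\sigma_2$ satisfies \eqref{metric} wherever $\lambda\in\Gamma_2$ and $\sigma_2\ge1$. Inequality \eqref{metric} is preserved under sums. It is also preserved, with a new constant, under $M\mapsto X=A^TMA$, because
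\[
A^{-T}(I+X^2)A^{-1}\le C(I+M^2). \qed
\]

If $\lambda$ denotes instead the eigenvalues of the complex Hessian, then $|\lambda|\le C|D^2u|$. The same computations give (H1), (H2) and \eqref{scalar} with $q=2$ for (a) and (b). For $\sigma_k=1$, real or complex, \eqref{scalar} holds with $q=k$. Indeed $\partial_i\sigma_k\ge c\,\sigma_k/|\lambda|$ in $\Gamma_k$ (see \cite{CW}), while $\sum\partial_i\sigma_k\le C|\lambda|^{k-1}$.

\medskip
\noindent\textbf{The exponent in (H3).}
Let $n=2$, $q>2$, and
\[
F=\log\det M+(q-2)\log M_{11}\quad\text{on }\{M>0\}.
\]
Then (H1) and (H2) hold, and $M^{-1}\le F_M\le(q-1)M^{-1}$. On $\{F=0\}$ the eigenvalues $\lambda_1\ge\lambda_2$ satisfy $\lambda_2/\lambda_1\ge\lambda_1^{-q}$. A unit vector $e$ either has $|Me|\ge\lambda_1/\sqrt2$, or has a component at least $1/\sqrt2$ along the second eigenvector. In both cases $F_M(e)\ge c\,(\tr F_M)(1+|Me|)^{-q}$.

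Following Pogorelov's ansatz, take $u=|x_1|^\gamma g(x_2)$ with $\gamma=2-2/q$, where
\[
\gamma\big[(\gamma-1)gg''-\gamma(g')^2\big]\big[\gamma(\gamma-1)g\big]^{q-2}=1,\qquad g(0)=1,\quad g'(0)=0 .
\]
Near the origin, $u$ solves the equation classically for $x_1\ne0$. On $\{x_1=0\}$ there are no upper test functions, and lower ones have nonpositive second derivative in $x_2$. So $u$ is a viscosity solution of class $C^{1,1-2/q}$ and no better. This is also the threshold in Theorem \ref{second}(ii).

\medskip
\noindent\textbf{The direction in (H3).}
The equation $\det(u_{j\bar k})=1$ in $\mathbb C^2$ satisfies \eqref{scalar} with $q=2$. It has B\l ocki's Lipschitz solution $2|z_2|(1+|z_1|^2)$ \cite{B}, which is not $C^1$.

\medskip
\noindent\textbf{The dependence on $x$.}
Let $0<\gamma<1$ and $u=g(x_1)+x_2^2/2$, where $g''=(x_1^2+\varepsilon^2)^{-\gamma/2}$ and $g'(0)=0$. Then
\[
\sigma_2(D^2u)=\alpha_1\sigma_1(D^2u),\qquad1/\alpha_1=1+(x_1^2+\varepsilon^2)^{\gamma/2}.
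\]
As $\varepsilon\to0$, conditions (H1) and (H3) hold uniformly, $\alpha_1$ is bounded in $C^\gamma$, and $Du$ is bounded. But $u_{11}(0)\to\infty$. Compare the examples of Bhattacharya--Shankar \cite{BS} for H\"older phases.

\begin{thebibliography}{WdY}

\bibitem[A]{A} Andrews, B., \emph{Noncollapsing in mean-convex mean curvature flow.} Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem[BS]{BS} Bhattacharya, A.; Shankar, R., \emph{Optimal regularity for Lagrangian mean curvature type equations.} Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem[B]{B} B\l ocki, Z., \emph{On the regularity of the complex Monge--Amp\`ere operator.} Contemp. Math. \textbf{222} (1999), 181--189.

\bibitem[CC]{CC} Caffarelli, L.; Cabr\'e, X., \emph{Fully Nonlinear Elliptic Equations.} Amer. Math. Soc., 1995.

\bibitem[CZZ]{CZZ} Chen, R.; Zhou, X.; Zhu, R., \emph{Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation.} arXiv:2608.29484.

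\bibitem[CW]{CW} Chou, K.-S.; Wang, X.-J., \emph{A variational theory of the Hessian equation.} Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem[D]{D} Ding, Q., \emph{Hessian estimates for Lagrangian mean curvature equation with Lipschitz critical and supercritical phases.} Preprint (2024).

\bibitem[GT]{GT} Gilbarg, D.; Trudinger, N. S., \emph{Elliptic Partial Differential Equations of Second Order.} 2nd ed., Springer, 1983.

\bibitem[GQ]{GQ} Guan, P.; Qiu, G., \emph{Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations.} Duke Math. J. \textbf{168} (2019), 1641--1663.

\bibitem[H]{H} Heinz, E., \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem.} J. Analyse Math. \textbf{7} (1959), 1--52.

\bibitem[IL]{IL} Ishii, H.; Lions, P.-L., \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations.} J. Differential Equations \textbf{83} (1990), 26--78.

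\bibitem[K]{K} Krylov, N. V., \emph{On the general notion of fully nonlinear second-order elliptic equations.} Trans. Amer. Math. Soc. \textbf{347} (1995), 857--895.

\bibitem[LW1]{LW1} Li, Z.; Wu, K., \emph{Interior Hessian estimates for the quadratic Hessian equation.} arXiv:2608.23233.

\bibitem[LW2]{LW2} Li, Z.; Wu, K., \emph{Interior Hessian estimates for $k$-convex solutions of Hessian quotient equations.} arXiv:2610.18252.

\bibitem[Lu]{Lu} Lu, S., \emph{Interior $C^2$ estimate for Hessian quotient equation in general dimension.} Ann. PDE \textbf{11} (2025).

\bibitem[MSY]{MSY} McGonagle, M.; Song, C.; Yuan, Y., \emph{Hessian estimates for convex solutions to quadratic Hessian equation.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{36} (2019), 451--454.

\bibitem[NV]{NV} Nadirashvili, N.; Vl\u adu\c t, S., \emph{Singular solution to special Lagrangian equations.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010), 1179--1188.

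\bibitem[P]{P} Pogorelov, A. V., \emph{The Minkowski Multidimensional Problem.} Winston \& Sons, 1978.

\bibitem[QY]{QY} Qiu, G.; Yan, J., \emph{Interior estimates for Hessian quotient equations.} arXiv:2609.24549.

\bibitem[SY1]{SY1} Shankar, R.; Yuan, Y., \emph{Hessian estimate for semiconvex solutions to the sigma-2 equation.} Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper 30.

\bibitem[SY2]{SY2} Shankar, R.; Yuan, Y., \emph{Hessian estimates for the sigma-2 equation in dimension four.} Ann. of Math. \textbf{201} (2025), 489--513.

\bibitem[U]{U} Urbas, J., \emph{Regularity of generalized solutions of Monge--Amp\`ere equations.} Math. Z. \textbf{197} (1988), 365--393.

\bibitem[WdY]{WdY} Wang, D.; Yuan, Y., \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions.} Amer. J. Math. \textbf{136} (2014), 481--499.

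\bibitem[WY]{WY} Warren, M.; Yuan, Y., \emph{Hessian estimates for the sigma-2 equation in dimension 3.} Comm. Pure Appl. Math. \textbf{62} (2009), 305--321.

\bibitem[Y]{Y} Yuan, Y., \emph{Global solutions to special Lagrangian equations.} Proc. Amer. Math. Soc. \textbf{134} (2006), 1355--1358.

\bibitem[Z]{Z} Zhou, X., \emph{Hessian estimates for Lagrangian mean curvature equation with sharp Lipschitz phase.} Preprint (2023).

\end{thebibliography}
\end{document}
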